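\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[in]{fullpage}
\usepackage{parskip}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sQ}{\mathscr{Q}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
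\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\ecodim}{ecodim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{para}{11pt}{3pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\begin{document}

\title{Macaulayfication with uniformly bounded singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\v{C}esnavi\v{c}ius showed that a quasi-excellent, Noetherian scheme has a Cohen--Macaulay modification that preserves its Cohen--Macaulay locus, but with no bound on the singularities that remain. Under a mild condition on imperfect residue fields, we bound their embedding dimension in terms of the dimension and of the embedding dimension along the open that is to be preserved. In particular, every reduced scheme of finite type over $\bZ$ or over a perfect field has a Macaulayfication that preserves the regular locus and whose embedding dimension is bounded by a function of the dimension alone. For varieties over an infinite perfect field of any characteristic, we also bound the multiplicities and achieve normality, at the cost of modifying the regular locus.
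\end{abstract}

\maketitle
\tableofcontents

\section{Uniform bounds as a step from Macaulayfication to resolution}

The resolution conjecture asks for a modification whose local rings are regular. Its Cohen--Macaulay counterpart is the following theorem.

\begin{thm}[\v{C}esnavi\v{c}ius, {\cite[Thm.~1.6]{Ces21}}]\label{ces}
A CM-quasi-excellent \textup{(}for instance, quasi-excellent\textup{)}, Noetherian scheme $X$ admits a projective, birational morphism $\wt X\to X$ from a Cohen--Macaulay scheme that is an isomorphism over the Cohen--Macaulay locus $\CM(X)$.
\end{thm}

Two numbers measure how far a Cohen--Macaulay local ring is from being regular: its embedding dimension and its multiplicity. In Theorem~\ref{ces} both are uncontrolled, even when $X$ has a single singular point. It is therefore natural to ask the following.

\begin{question}\label{main-q}
Given a dense open $U\subset\CM(X)$, is there a Macaulayfication that preserves $U$ and whose singularities are bounded in terms of those of $U$ and of $\dim X$, regardless of how singular $X$ is along $X\setminus U$?
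\end{question}

The main goal of this article is a positive answer for the embedding dimension. The only restriction beyond quasi-excellence and finite dimension concerns imperfect residue fields.

\begin{defn}\label{small}
A field is \emph{$n$-small} if it is finitely generated of transcendence degree $\le n$ over a subfield $k$ that is either perfect or of characteristic $p>0$ with $[k:k^p]\le n$.
\end{defn}

\begin{eg}\label{small-eg}
The residue fields of a $\bQ$-scheme are $n$-small for every $n$. Those of a scheme of dimension $\le n$ that is of finite type over $\bZ$ or over a perfect field are $n$-small. For a Noetherian $F$-finite scheme, or a scheme of finite type over a complete, Noetherian, local ring with an $F$-finite residue field, they are all $n$-small for some $n$.
\end{eg}

\begin{thm}[Theorem~\ref{main-pf}]\label{main}
For every $n\ge 2$ there is an explicit integer $c(n)$ with the following property. Let $X$ be a quasi-excellent, Noetherian scheme of dimension $\le n$, and let $U\subset\CM(X)$ be a dense open of $X$. Suppose that the local rings of $U$ have embedding dimension $\le n$ and that the residue fields of $X\setminus U$ are $n$-small. Then there is a projective, birational morphism
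\[
\wt X\to X
\]
that is an isomorphism over $U$ such that $\wt X$ is Cohen--Macaulay and
\[
\edim(\sO_{\wt X,\,x})\le c(n)\quad\text{for every}\quad x\in\wt X.
\]
\end{thm}

The scheme $X$ need not be reduced, separated, or of finite type over any base, and $U=\CM(X)$ is allowed. In contrast to Theorem~\ref{ces}, CM-quasi-excellence would not suffice, even in dimension $1$; see Proposition~\ref{sharp}. Choosing $U=\Reg(X)$ gives the following consequence, in which the bound does not depend on the characteristic.

\begin{cor}\label{cor-reg}
For $d\ge2$, every reduced scheme $X$ of dimension $\le d$ that is of finite type over $\bZ$ or over a perfect field has a projective Macaulayfication that is an isomorphism over $\Reg(X)$ and whose local rings have embedding dimension $\le c(d)$.
\end{cor}

Thus, to resolve such schemes in a given dimension, it suffices to treat Cohen--Macaulay singularities that formally embed into a regular scheme of one fixed dimension. Choosing $U$ to be a generic fiber instead, we refine the integral models of \cite[Cor.~1.8]{Ces21}.

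\begin{cor}\label{cor-models}
Let $K$ be a number field, let $n\ge1$, and let $X$ be a proper, Cohen--Macaulay $K$-scheme whose local rings have embedding dimension $\le n$. Every proper, flat $\sO_K$-model of $X$ is dominated by a proper, flat, Cohen--Macaulay $\sO_K$-model whose local rings have embedding dimension $\le c(n+1)$.
\end{cor}

Here the new model is flat because it has no embedded associated points and its generic points lie in $X$.

A Cohen--Macaulay local ring of dimension $d$ and multiplicity $e$ has embedding dimension $\le e+d-1$ by \cite{Abh67}, so a bound on multiplicities is the stronger requirement. We meet it for varieties, in every characteristic, but without preserving a prescribed open.

\begin{thm}[Theorem~\ref{mult-pf}]\label{mult}
Every reduced, separated scheme $X$ of finite type and of dimension $\le d$ over an infinite perfect field admits a projective, birational morphism $\wt X\to X$ such that $\wt X$ is normal and Cohen--Macaulay, and all its local rings have multiplicity at most
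\[
\mu(d):=\prod_{j=2}^{d}(2j+2)^j\,j!.
\]
\end{thm}

\begin{rem}
The best answer to Question~\ref{main-q} would bound the multiplicities while preserving $U$. We do not prove this. Nor do we claim that our constants are close to optimal: $c(n)$ is a tower of exponentials of height $n$.
\end{rem}

\begin{pp}[Previous work]\label{previous}
Macaulayfication was initiated by Faltings \cite{Fal78}, carried out in arbitrary dimension by Kawasaki \cite{Kaw00}, and made to preserve the Cohen--Macaulay locus in \cite{Ces21}. Extending work of Brodmann, MacBrough \cite{Mac26} recently obtained normal Macaulayfications of reduced, separated, flat schemes of finite type over an infinite field or a mixed characteristic discrete valuation ring. To our knowledge, none of these results bounds the remaining singularities independently of $X$.

Resolution of singularities is known for reduced, quasi-excellent, Noetherian $\bQ$-schemes \cite{Hir64,Tem08} and in dimension $\le3$ \cite{CP19}. For varieties over perfect fields whose characteristic is large relative to the dimension, a proof of the existence of a projective resolution is sketched in \cite{Rep26}, and proofs in all characteristics have been announced in \cite{Hu26,Tia26}. We use none of these works. Theorem~\ref{mult} is of interest for $d\ge4$ in small characteristic. Theorem~\ref{main} is of interest in mixed characteristic as well, and for singular $U$ it is not a formal consequence of resolution, even over $\bC$.
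\end{pp}

\begin{pp}[The method]\label{method}
Both theorems rest on Albanese's idea \cite{Alb24} (see also \cite{Cut09}) of projecting from a bad point: this loses few sections of a linear system but much of its degree, so it cannot go on for long. Classically it yields a birationally equivalent variety, which need not map to the original one and need not be Cohen--Macaulay.

For Theorem~\ref{main}, we replace linear systems by submodules $V$ of finite colength in a module of forms over a regular local ring, and we replace the degree by the colength of a product $WV^{h+1}$. The fixed factor $W$ provides the map to the original scheme, and the finiteness of the colength keeps the modification inside the closed fiber. A count of monomials, in the spirit of Lech's inequality \cite{Lec60} and of its use by Mumford \cite{Mum77}, shows that the colength of the product grows at most linearly with that of $V$. Each projection, however, increases it in proportion to a tangent space. An extremal $V$ therefore has bounded tangent spaces (\S\ref{sec-princ}). We then blow up the centers of Kawasaki and \v{C}esnavi\v{c}ius, which adds only boundedly many tangent directions (\S\ref{sec-local}), and globalize as in \cite{Ces21}, one codimension at a time (\S\ref{sec-global}).

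This last blowing up loses control of multiplicities. For Theorem~\ref{mult} we therefore fiber in curves instead (\S\ref{sec-mult}), as in \cite{dJ96} and \cite{BP96}. Earlier uses of such fibrations for Macaulayfication are recorded in \cite[\S1.12]{Ces21}.
\end{pp}

\begin{pp}[Notation and conventions]\label{conv}
For a Noetherian local ring $(A,\fm)$ we set $\edim A:=\dim_{A/\fm}\fm/\fm^2$ and $\ecodim A:=\edim A-\dim A$. We write $e(\fb)$ for the Samuel multiplicity of an $\fm$-primary ideal $\fb$, and $e(A):=e(\fm)$. A divisor is an effective Cartier divisor.

For a scheme $Y$ of finite type over $A$, we let $Y^\circ$ be the complement of the closed fiber. A coherent ideal on $Y$ is \emph{vertical} if it contains a power of $\fm$, and a \emph{vertical blowing up} is the blowing up of such an ideal. More generally, a blowing up is \emph{$U$-admissible} if its center misses the open $U$. Such blowings up are stable under composition \cite[080B]{SP}.

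We let $\tau(Y/A)$ be the largest dimension of a fiber $\Omega_{Y/A}\otimes k(y)$. Locally, $Y$ is unramified over $\bA^{\tau(Y/A)}_A$. Hence, if $A$ is regular, then
\begin{equation}\label{edim-tau}
\edim(\sO_{Y,\,y})\le\tau(Y/A)+\dim A\quad\text{for every}\quad y\in Y.
\end{equation}
Finally, a Noetherian scheme is locally equidimensional and universally catenary if and only if its completed local rings are equidimensional, and this property passes to blowings up \cite[\S2.2, Lem.~2.3]{Ces21}.
\end{pp}

\section{Principalization with bounded tangent spaces}\label{sec-princ}

The goal of this section is Theorem~\ref{princ}. It makes a vertical ideal on a product of projective spaces invertible while keeping the tangent spaces bounded independently of the ideal.

\begin{pp}[The setup]\label{setup}
Let $(\Lambda,\fm,k)$ be a regular local ring of positive dimension. If $k$ is perfect, set $q:=1$ and $h:=2$. Otherwise, let $p$ be its characteristic, assume that $q:=[k:k^p]$ is finite, and set $h:=p$. Fix $a,r\ge0$ and put
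\[
P:=\bP^a_\Lambda\times_\Lambda\bP^r_\Lambda,\qquad S_b:=\Gamma(P,\sO(b,b)),\qquad C:=(2h+3)^{\dim\Lambda+a+r+2}.
\]
A \emph{lattice} in $S_b$ is a $\Lambda$-submodule $V$ whose colength $\ell(V):=\operatorname{length}_\Lambda(S_b/V)$ is finite. Products of lattices, formed in the ring $\bigoplus_b S_b$, are lattices. A lattice $V\subset S_b$ generates $\sV(b,b)$ for a vertical ideal $\sV\subset\sO_P$.
\end{pp}

\begin{lemma}\label{growth}
For lattices $W,V\subset S_b$ we have
\[
\ell(WV^{h+1})\le C\,(\ell(W)+\ell(V)).
\]
\end{lemma}

\begin{proof}
Let $x=(x_0,\dots,x_a)$ and $y=(y_0,\dots,y_r)$ be the homogeneous coordinates, and write $\gr_\fm\Lambda=k[t_1,\dots,t_{\dim\Lambda}]$. For a nonzero form $f$, let $\init(f)$ be the lexicographically largest monomial in $t,x,y$ that occurs in its $\fm$-adic initial form. Then $\init(ff')=\init(f)\init(f')$. Call a monomial of bidegree $(b,b)$ in $x,y$ a \emph{gap} of $V$ if it is not $\init(f)$ for any $f\in V$. Passage to initial forms and then to leading monomials preserves colengths, so every lattice $V$ has exactly $\ell(V)$ gaps.

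Set $g:=h+2$, and let $\mu$ be a monomial of bidegree $(gb,gb)$. List its variables with multiplicity, equal variables being adjacent: first the $x$'s, then the $y$'s, then the $t$'s. Dealing out this list cyclically into $g$ piles gives a factorization $\mu=\nu_1\cdots\nu_g$ into monomials of bidegree $(b,b)$. For each $i$ and each variable, the exponents of that variable in $\mu$ and in $\nu_i^g$ differ by at most $g-1$. Hence a given monomial occurs as a factor $\nu_i$ for at most $(2g-1)^{\dim\Lambda+a+r+2}=C$ monomials $\mu$.

If no $\nu_i$ is a gap of $W$ or of $V$, then $\mu$ is not a gap of $WV^{h+1}$. The inequality follows.
\end{proof}

The next lemma goes in the opposite direction: imposing vanishing at a point with a large tangent space increases $\ell(WV^{h+1})$ much faster than $\ell(V)$.

\begin{lemma}\label{gain}
Let $W,V\subset S_b$ be lattices with associated ideals $\sW,\sV$, and suppose that $W$ defines a closed immersion of $\Bl_\sW(P)$ into a projective space over $\Lambda$. Let $z$ be a closed point of $Q:=\Bl_{\sW\sV}(P)$, and set $\tau:=\dim_{k(z)}\Omega_{Q/\Lambda}\otimes k(z)$. There is a lattice $V'\subsetneq V$ with
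\[
\ell(WV'^{\,h+1})-\ell(WV^{h+1})\ \ge\ \frac{\tau}{q}\,\bigl(\ell(V')-\ell(V)\bigr).
\]
\end{lemma}

\begin{proof}
The point $z$ lies over $\fm$, and $F:=k(z)$ is finite over $k$. Set $\Omega:=\Omega_{Q/\Lambda}\otimes F$. Each of $W$ and $V$ generates a line bundle on $Q$. Choose $w_0\in W$ and $v_0\in V$ that generate these bundles at $z$. Dividing by $w_0$ and by $v_0$, we regard $W$ and $V$ as $\Lambda$-submodules of $\sO_{Q,\,z}$ that contain $1$. Since $Q$ is the blowing up of $\Bl_\sW(P)$ along $\sV$, the system $WV$ defines a closed immersion of $Q$. Thus there are $u_1,\dots,u_\tau\in WV$ whose differentials form an $F$-basis of $\Omega$.

Let $V'$ be the kernel of the evaluation $V\to F$. The image of the latter is a $k$-vector space of dimension $\rho:=\ell(V')-\ell(V)\ge1$. The differential
\[
\delta\colon WV^{h+1}\to\Omega
\]
is $\Lambda$-linear, and it kills $WV'^{\,h+1}\subset\fm_z^2$. It therefore suffices to show that $\dim_k\im(\delta)\ge\rho\tau/q$.

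Suppose first that $k$ is imperfect, so that $h=p$. Choose $v_1,\dots,v_\rho\in V$ whose values at $z$ are linearly independent over $k$. The elements $v_i(z)^p$ are linearly independent over $k^p$, so their $k$-span has dimension $\ge\rho/q$. Since
\[
\delta(v_i^pu_j)=v_i(z)^p\,du_j
\]
and the $du_j$ are independent over $F$, the claim follows.

Now suppose that $k$ is perfect, so that $h=2$, and extend scalars along $\Lambda\to\ov k$. The preimage of $z$ in $Q_{\ov k}$ is a finite set of reduced points, and $\Omega\otimes_k\ov k$ is the direct sum of the cotangent spaces there. The evaluation of $V\otimes_\Lambda\ov k$ on this set has rank $\rho$. Hence there are points $z_1,\dots,z_\rho$ in it and elements $v_1,\dots,v_\rho\in V\otimes_\Lambda\ov k$ with $v_i(z_i)=1$ and $v_i(z_l)=0$ for $l\ne i$. The function
\[
v_i^2\cdot\bigl(u_j-u_j(z_i)\bigr)
\]
comes from $WV^3\otimes_\Lambda\ov k$. Its differential is $du_j$ at $z_i$ and $0$ at $z_l$ for $l\neq i$. These $\rho\tau$ differentials are linearly independent, as required.
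\end{proof}

\begin{thm}\label{princ}
In the setting of \textup{\S\ref{setup}}, for every vertical ideal $\sW\subset\sO_P$ there is a vertical ideal $\sV\subset\sO_P$ such that
\[
\tau(\Bl_{\sW\sV}(P)/\Lambda)\le q\,(C+1).
\]
\end{thm}

\begin{proof}
Choose $b\ge1$ such that $\sW(b-1,b-1)$ is globally generated. The lattice $W:=\Gamma(P,\sW(b,b))$ then generates $\sW(b,b)$ and defines a closed immersion of $\Bl_\sW(P)$. For a lattice $V\subset S_b$, consider the integer
\[
\Phi(V):=\ell(WV^{h+1})-(C+1)\,\ell(V).
\]
By Lemma~\ref{growth}, we have $\Phi(V)\le C\,\ell(W)$, so some $V$ maximizes $\Phi$. Let $\sV$ be its ideal. If the fiber of $\Omega_{\Bl_{\sW\sV}(P)/\Lambda}$ at a closed point had dimension $>q(C+1)$, then Lemma~\ref{gain} would give a lattice $V'$ with $\Phi(V')>\Phi(V)$. Thus the bound holds at the closed points, and by semicontinuity it holds everywhere.
\end{proof}

\section{Bounded Macaulayfication over a complete local ring}\label{sec-local}

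In Proposition~\ref{local} we carry out the inductive step of the proof of Theorem~\ref{main}. The idea is to embed the part that is already under control into a projective space of bounded dimension and to apply Theorem~\ref{princ} there. Cohen--Macaulayness comes from the following result, for which we need the shape of the center that is constructed in its proof.

\begin{thm}[{\cite[Prop.~4.4 and its proof]{Ces21}}, building on \cite{Kaw00}]\label{kaw}
Let $(R,\fm)$ be a complete, Noetherian, local ring, and let $Y$ be a connected, locally equidimensional, projective $R$-scheme whose closed fiber is a divisor and for which $Y^\circ$ is Cohen--Macaulay. There are locally principal ideals $\sJ_1,\dots,\sJ_m\subset\sO_Y$, with $m\le\dim Y$ and with $\sJ_1$ a power of $\fm\sO_Y$, such that the blowing up of $Y$ along the vertical ideal
\[
\textstyle\prod_{i=1}^m(\sJ_1+\dots+\sJ_i)
\]
is Cohen--Macaulay.
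\end{thm}

\begin{rem}\label{kaw-tau}
This blowing up $Y'\to Y$ may be performed one factor at a time. Once $\sJ_1+\dots+\sJ_{i-1}$ has become invertible, the next factor is locally generated by two elements, so its blowing up locally embeds into a relative $\bP^1$. Hence $\Omega_{Y'/Y}$ is locally generated by $\dim Y$ elements.
\end{rem}

We will use the following form of the classical generic projection argument.

\begin{lemma}\label{embed}
Let $(A,\fm)$ be a Noetherian local ring, and let $Y$ be a projective $A$-scheme of dimension $\le n$ with a very ample line bundle $\sL$. If $r\ge\max(2n+1,\,n+\tau(Y^\circ/A))$, then there are $w_0,\dots,w_r\in\Gamma(Y,\sL)$ that define a closed immersion $Y^\circ\hookrightarrow(\bP^r_A)^\circ$.
\end{lemma}

\begin{proof}
The module $T:=\Gamma(Y,\sL)$ generates the sheaf $\sE_1:=\mathrm{pr}_1^*\sL\oplus\mathrm{pr}_2^*\sL$ on the complement of the diagonal in $Y^\circ\times_AY^\circ$. It also generates the sheaf $\sE_2$ of first order principal parts of $\sL$ on $Y^\circ$ over $A$. Thus $T$ generates $\sO(1)$ on $H:=\bP(\sE_1)\sqcup\bP(\sE_2)$, a scheme of dimension $\le r$.

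For any finitely many points $\eta_i\in H$, some element of $T$ vanishes at none of them. Indeed, the $\eta_i$ lie over nonmaximal primes, so some $\alpha\in\fm$ vanishes at none of them. The powers of $\alpha$ are then pairwise distinct in each $k(\eta_i)$. If $g_1,\dots,g_l$ generate $T$, then $\sum_j\alpha^{sj}g_j$ vanishes at $\eta_i$ for only finitely many $s\ge1$.

Applying this repeatedly to the generic points of the common zero locus, we find $w_0,\dots,w_r\in T$ that have no common zero on $H$, that is, that generate $\sE_1$ and $\sE_2$. They define a proper morphism $Y^\circ\to(\bP^r_A)^\circ$ that is universally injective and unramified, hence a closed immersion.
\end{proof}

\begin{prop}\label{local}
Let $n\ge2$, and let $R$ be a complete, Noetherian, local ring with $0<\dim R\le n$ and with an $n$-small residue field. Let $Y$ be a locally equidimensional, projective $R$-scheme of dimension $\le n$ such that the local rings of $Y^\circ$ are Cohen--Macaulay of embedding dimension $\le N$. There is a vertical blowing up of $Y$ whose local rings are Cohen--Macaulay of embedding dimension at most
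\[
(2n+3)^{N+6n+5}.
\]
\end{prop}

\begin{proof}
After a vertical blowing up, we may assume that the closed fiber of $Y$ is a divisor. In particular, $Y^\circ$ is schematically dense in $Y$.

\emph{Step 1: a regular base.} Write the residue field of $R$ as a finite extension of $k(z_1,\dots,z_a)$, with $a\le n$ and $k$ as in Definition~\ref{small}. Let $\Lambda_0$ be $k$ if $\operatorname{char}k=0$, and a Cohen ring of $k$ otherwise. By formal smoothness, the inclusion of $k$ into the residue field lifts to a local map $\Lambda_0\to R$ (see \cite[0.19.6.1, 0.19.8.6]{EGA}). A system of parameters of $R$ and lifts of the $z_i$ extend it to
\[
\Lambda[z_1,\dots,z_a]\to R,\quad\text{where}\quad\Lambda:=\Lambda_0[[t_1,\dots,t_{\dim R}]].
\]
Let $\fm$ be the maximal ideal of $\Lambda$, and let $A$ be the completed local ring of $\Lambda[z]$ at the prime $\fm\Lambda[z]$. Then $A$ is regular, $\dim A=\dim\Lambda\le n+1$, and $R$ is a finite $A$-algebra. Thus $Y$ is projective over $A$, and the meanings of $Y^\circ$ and of ``vertical'' over $A$ and over $R$ agree.

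\emph{Step 2: an embedding of $Y^\circ$.} We claim that $\tau(Y^\circ/A)\le N+3n+1$. By semicontinuity, it suffices to consider a point $y\in Y^\circ$ that is closed in its fiber, say over $\fp\subset A$. There is an exact sequence
\[
\fm_y/\fm_y^2\to\Omega_{Y/A}\otimes k(y)\to\Omega_{k(y)/k(\fp)}\to0.
\]
Its last term vanishes in characteristic $0$. In characteristic $p$, its dimension is at most
\[
\log_p[k(y):k(y)^p]=\log_p[k(\fp):k(\fp)^p]\le\log_p[k:k^p]+a+\dim A\le3n+1,
\]
because $A/\fp$ is finite over a power series ring over $k(z)$ in at most $\dim A$ variables. This proves the claim.

Set $r:=N+4n+1$. Lemma~\ref{embed} gives sections $w_0,\dots,w_r$ that define a closed immersion $Y^\circ\hookrightarrow(\bP^r_A)^\circ$. Let $\ov Y\subset\bP^r_A$ be its schematic closure. The base ideal of the $w_i$ is vertical. Its blowing up $\Gamma\to Y$ has a proper map $\Gamma\to\ov Y$ that is an isomorphism over $Y^\circ$.

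\emph{Step 3: bounding the tangent spaces.} A proper map that is an isomorphism over a quasi-compact open is dominated by a blowing up whose center misses that open (\cite[I.5.7.12]{RG71}, \cite[081T]{SP}). Hence there is a vertical ideal $\sW$ on $\bP^r_A$ such that $\Bl_\sW(\ov Y)\to\ov Y$ factors through $\Gamma$. Every $A/\fm^iA$ is a localization of $(\Lambda/\fm^i)[z]$. Therefore $\sW$ is the pullback of a vertical ideal, still denoted $\sW$, on $P:=\bP^a_\Lambda\times_\Lambda\bP^r_\Lambda$. Let $\sV$ be the ideal supplied by Theorem~\ref{princ}, and set
\[
Y_1:=\Bl_{\sW\sV}(\ov Y).
\]
This is a closed subscheme of the base change of $\Bl_{\sW\sV}(P)\to\bP^a_\Lambda$ along $\Spec A\to\bP^a_\Lambda$. Consequently, $\Omega_{Y_1/A}$ is a quotient of the pullback of $\Omega_{\Bl_{\sW\sV}(P)/\Lambda}$. The constants of \S\ref{setup} satisfy $q,h\le n$, so
\begin{equation}\label{tau-Y1}
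\tau(Y_1/A)\le n\,\bigl((2n+3)^{N+6n+4}+1\bigr).
\end{equation}
The scheme $Y_1$ maps to $\Gamma$. The universal property of blowing up thus gives maps in both directions between $Y_1$ and $\Bl_{\sW\sV}(\Gamma)$. They are mutually inverse because they are so on the schematically dense open $Y^\circ$. It follows that $Y_1$ is a vertical blowing up of $Y$. In particular, it is locally equidimensional of dimension $\le n$, and its closed fiber over $R$ is a divisor.

\emph{Step 4: Macaulayfication.} Apply Theorem~\ref{kaw} to the connected components of $Y_1$ to obtain a Cohen--Macaulay vertical blowing up $Y_2\to Y_1$. By Remark~\ref{kaw-tau}, we have $\tau(Y_2/A)\le\tau(Y_1/A)+n$. By \eqref{edim-tau} and \eqref{tau-Y1}, the local rings of $Y_2$ therefore have embedding dimension at most
\[
n\,\bigl((2n+3)^{N+6n+4}+1\bigr)+2n+1\le(2n+3)^{N+6n+5}.\qedhere
\]
\end{proof}

\section{Bounded Macaulayfication of quasi-excellent schemes}\label{sec-global}

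Each use of Proposition~\ref{local} enlarges the bound, so an unstructured Noetherian induction would not give a uniform constant. Instead, we treat all the points of a given height at once. The following standard lemma ensures that only finitely many of them need attention.

\begin{lemma}\label{open}
For an excellent, locally equidimensional, Noetherian scheme $Y$ and an integer $N$, the set
\[
G_N(Y):=\{y\in Y\mid \sO_{Y,\,y}\text{ is Cohen--Macaulay and }\ecodim(\sO_{Y,\,y})\le N\}
\]
is open.
\end{lemma}

\begin{proof}
The Cohen--Macaulay locus is open, so we only consider the second condition. It suffices to show that if it holds at $y$, then it holds on a nonempty open of $\ov{\{y\}}$ and at every generization of $y$.

On a neighborhood of $y$, the reduced subscheme $\ov{\{y\}}$ is regular and is cut out by $\edim(\sO_{Y,\,y})$ equations. At its points $y'$ we then have $\ecodim(\sO_{Y,\,y'})\le\ecodim(\sO_{Y,\,y})$.

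Now let $\fp$ be a prime of $A:=\sO_{Y,\,y}$, and let $\fq\subset\wh A$ be a minimal prime over $\fp\wh A$. The formal fibers are regular, so $\fp\wh A_\fq=\fq\wh A_\fq$, and hence $\ecodim A_\fp=\ecodim\wh A_\fq$ by flatness. Write $\wh A=S/I$ with $S$ regular local of dimension $\edim A$. As $\wh A$ is equidimensional, all the minimal primes of $I$ have height $\ecodim A$. Thus $\ecodim\wh A_\fq\le\ecodim A$.
\end{proof}

\begin{thm}\label{main-pf}
For $n\ge2$, define
\[
N_0:=n,\qquad N_{j+1}:=(2n+3)^{N_j+7n+5},\qquad c(n):=N_n+n.
\]
Let $X$ and $U$ be as in Theorem~\textup{\ref{main}}, and let $Z\subset X$ be a closed subscheme disjoint from $U$. There are a finite, birational map $X'\to X$ that is an isomorphism over $U$ and a $U$-admissible blowing up $\wt X\to X'$ such that $U$ is dense in $\wt X$, the preimage of $Z$ in $\wt X$ is a divisor, and the local rings of $\wt X$ are Cohen--Macaulay of embedding dimension $\le c(n)$.
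\end{thm}

\begin{proof}
By \cite[Cor.~2.14]{Ces21}, there is a finite, birational $X'\to X$ that is an isomorphism over the $(S_2)$-locus, and hence over $U$, with $X'$ locally equidimensional and universally catenary. The assumptions pass to $X'$, so we may assume that $X=X'$. All the blowings up of $X$ are then excellent and locally equidimensional.

We construct, by induction on $j\ge0$, a $U$-admissible blowing up $Y_j\to X$ and a closed subset $Z_j\subset X\setminus U$ such that
\begin{equation}\label{induct}
\text{the points of $Z_j$ have height $>j$, and the preimage of $X\setminus Z_j$ lies in $G_{N_j}(Y_j)$.}
\end{equation}
We begin with $Y_0:=\Bl_Z(X)$ and $Z_0:=X\setminus U$.

Suppose that $Y_j$ and $Z_j$ have been constructed. The points of $Z_j$ of height $j+1$ are generic points of $Z_j$, so there are finitely many of them. Let $x$ be one, and set $R:=\wh\sO_{X,\,x}$ and $Y:=Y_j\times_X\Spec R$. As a blowing up of the equidimensional, complete ring $R$, the scheme $Y$ is locally equidimensional of dimension $\le n$. The map $Y\to Y_j$ is flat with regular fibers, because $X$ is quasi-excellent, and it carries $Y^\circ$ into $G_{N_j}(Y_j)$. Hence the local rings of $Y^\circ$ are Cohen--Macaulay of embedding codimension $\le N_j$, and so of embedding dimension $\le N_j+n$.

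Proposition~\ref{local} now gives a vertical ideal on $Y$ whose blowing up is Cohen--Macaulay of embedding dimension $\le N_{j+1}$. The closed subscheme that it cuts out lies over an Artinian quotient of $R$, so it is also a closed subscheme of $Y_j\times_X\Spec\sO_{X,\,x}$. Let $\sJ_x\subset\sO_{Y_j}$ be the ideal of its schematic closure, which lies over $\ov{\{x\}}$. Define $Y_{j+1}$ to be the blowing up of $Y_j$ along the product of the $\sJ_x$.

Over $X\setminus Z_j$ nothing has changed. Over each $\Spec\sO_{X,\,x}$ only the factor $\sJ_x$ is nontrivial. Blowing up commutes with flat base change, and base change to $\wh\sO_{X,\,x}$ preserves the completed local rings of the points above $x$. Thus these points lie in $G_{N_{j+1}}(Y_{j+1})$. Let $Z_{j+1}\subset X$ be the image of the complement of $G_{N_{j+1}}(Y_{j+1})$. It is closed by Lemma~\ref{open}, is contained in $Z_j$, and contains no point of height $j+1$. This proves \eqref{induct} for $j+1$.

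Since $\dim X\le n$, the set $Z_n$ is empty, and we take $\wt X:=Y_n$. It is a $U$-admissible blowing up of $Y_0$, so $U$ is dense in it and the preimage of $Z$ is a divisor.
\end{proof}

The composite $\wt X\to X$ is projective by \cite[Rem.~5.4]{Ces21}, so Theorem~\ref{main} follows. The proof used the regularity of the formal fibers, and their Cohen--Macaulayness alone would not be enough.

\begin{prop}\label{sharp}
For every $s\ge1$ there is a $1$-dimensional, CM-excellent, local domain $R$ with residue field $\bC$ such that every proper $R$-scheme whose generic fiber is $\Spec(\operatorname{Frac}R)$ has a local ring of embedding dimension $\ge s$.
\end{prop}

\begin{proof}
By Lech's theorem \cite{Lec86}, a complete, Noetherian, local ring of positive depth that contains a field is the completion of a Noetherian local domain. Thus there is such a domain $R$ with
\[
\wh R\simeq\bC[[t,x_1,\dots,x_s]]/(x_1,\dots,x_s)^2.
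\]
It is Cohen--Macaulay, hence CM-excellent by \cite[Rem.~1.4]{Ces21}. For a proper $R$-scheme $Y$ as in the statement, the local ring of $Y_{\wh R}$ at the point above the generic point of $\wh R$ has embedding dimension $s$. This point specializes to a point $y$ of the closed fiber. The local ring at $y$ is a quotient of a regular local ring, so its embedding dimension is at least that of any of its localizations, and hence is $\ge s$. Its completion is that of a local ring of $Y$.
\end{proof}

\section{Bounded multiplicities for varieties}\label{sec-mult}

We turn to Theorem~\ref{mult}, whose proof is independent of the previous sections. We first find a modification that is a cover of $\bP^d$ with bounded local degrees, and then make this cover flat by modifying only a base of dimension $d-1$.

Throughout, $k$ is an infinite perfect field and a variety is a geometrically integral, separated $k$-scheme of finite type. Base change to $\ov k$ commutes with normalization and preserves multiplicities. The multiplicity at any point equals that at a general closed point of its closure, so it suffices to bound multiplicities at closed points.

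\begin{pp}[Degrees of linear systems]\label{degrees}
Let $K$ be the function field of a $d$-dimensional variety with $d\ge1$, and let $E\subset K$ be a nonzero, finite dimensional subspace. Choose a projective model $Y$ on which the fractional ideal $\sL:=E\cdot\sO_Y$ is invertible. The intersection number $\deg(E):=(\sL^d)\ge0$ is independent of $Y$ and of extensions of $k$.

For $0\ne E'\subset E$ we have $\deg(E')\le\deg(E)$, because on a common model both line bundles are nef and their difference is effective. If $E'$ generates $\fb\sL$ for an ideal $\fb$ that cuts out a finite subscheme of $Y$, then blowing up $\fb$ gives (see \cite[\S4.3, Prop.~4.4]{Ful98})
\begin{equation}\label{drop}
\textstyle\deg(E')=\deg(E)-\sum_{y\in V(\fb)}e(\fb_y)\le\deg(E)-\sum_{y\in V(\fb)}e(\sO_{Y,\,y}).
\end{equation}
\end{pp}

The following is Albanese's argument. We add a fixed factor $W$ to retain the map to $X$, and we square the moving factor to handle conjugate points.

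\begin{prop}\label{albanese}
Every projective variety $X$ of dimension $d\ge1$ admits a birational morphism $Y\to X$ from a normal, projective variety whose multiplicities are at most $M:=2^d\,d!$.
\end{prop}

\begin{proof}
Let $H$ be a very ample divisor on $X$, and set $W:=\Gamma(X,\sO(H))\subset k(X)$. Consider the nonzero, finite dimensional subspaces $V\subset k(X)$ that satisfy
\begin{equation}\label{ratio}
\deg(WV^2)<(M+1)(\dim V-1).
\end{equation}
They exist: for $V=\Gamma(X,\sO(NH))$, the left side is $(2N+1)^d(H^d)$, whereas $\dim V\sim N^d(H^d)/d!$ as $N\to\infty$. Choose such a $V$ of the least possible dimension $m$. Then $m\ge2$. Let $Y$ be the normalization of the closure of the graph of $X\dashrightarrow\bP(V)$. We view the elements of $W$ and of $V$ as sections of the line bundles that they generate on $Y$.

Suppose that a closed point $y\in Y$ has multiplicity $\ge M+1$. Let $V'\subset V$ be the subspace of sections that vanish at $y$, and let $\rho\ge1$ be its codimension. Since $k(y)/k$ is separable, there are points $y_1,\dots,y_\rho\in Y(\ov k)$ above $y$ and a basis $v_1,\dots,v_m$ of $V_{\ov k}$ such that $v_j(y_i)\ne0$ if and only if $i=j$. Let $E'\subset(WV^2)_{\ov k}$ be the space of sections that vanish at $y_1,\dots,y_\rho$.

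The space $E'$ contains $Wv_iv_j$ for $i\ne j$ and $Wv_j^2$ for $j>\rho$. Hence it is nonzero, and each of its base points has the same image in $\bP(V)$ as some $y_i$. It also contains $wv_i^2$ whenever $w\in W_{\ov k}$ vanishes at $y_i$, so this base point has the same image as $y_i$ in $X$ too. As $Y\to X\times\bP(V)$ is finite, the base locus of $E'$ is finite. By \eqref{drop} and \eqref{ratio},
\[
0\le\deg(E')\le\deg(WV^2)-(M+1)\rho<(M+1)(\dim V'-1).
\]
In particular, $V'\ne0$. Since $(WV'^{\,2})_{\ov k}\subset E'$, the space $V'$ satisfies \eqref{ratio}. This contradicts the minimality of $m$.
\end{proof}

\begin{pp}[Local degrees]\label{local-degree}
Over $\ov k$, let $f\colon Y\to P$ be a morphism between varieties of the same dimension, with $P$ normal, and let $y$ be a closed point that is isolated in its fiber. The \emph{local degree} $\deg_yf$ is the generic rank of the henselization $\sO^h_{Y,\,y}$ as a module over $\sO^h_{P,\,f(y)}$. The additivity formula for multiplicities gives
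\begin{equation}\label{mult-formula}
e(\sO_{Y,\,y})\le e(\fm_{f(y)}\sO_{Y,\,y})=\deg_yf\cdot e(\sO_{P,\,f(y)}).
\end{equation}
The local degree is upper semicontinuous on the quasi-finite locus. Indeed, after an \'etale base change, $y$ has a neighborhood that is finite over the base and in which $y$ is alone in its fiber. In this neighborhood the local degrees along every fiber add up to $\deg_yf$.
\end{pp}

\begin{lemma}\label{projection}
Let $Y$ be a projective variety of dimension $d\ge1$ whose multiplicities are $\le M$. There is a finite, generically \'etale map $\pi\colon Y\to\bP^d_k$ whose local degrees are $\le(d+1)^dM$.
\end{lemma}

\begin{proof}
Let $\sL$ be very ample, and let $T$ be the affine space of tuples $f=(f_0,\dots,f_d)$ of sections of $\sL^{d+1}$. Since $k$ is infinite, it suffices to show that a general $f$ works, so we may assume that $k=\ov k$. A general $f$ is generically \'etale because $\sL^{d+1}$ is very ample.

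Call a pair $(y,f)$ \emph{good} if $f(y)\ne0$, the point $y$ is isolated in its fiber, and $\deg_yf\le(d+1)^dM$. By \eqref{mult-formula}, $\deg_yf$ equals the local degree at $(y,f)$ of the universal map $Y\times T\dashrightarrow\bP^d\times T$, because coordinates on $T$ form a regular sequence on $Y\times T$. Hence goodness is an open condition. It remains to show that, for a fixed $y$, the bad $f$ have codimension $\ge d+1$ in $T$: the bad pairs will then form a set of dimension $<\dim T$.

The condition $f(y)=0$ has codimension $d+1$. The group $\mathrm{GL}_{d+1}$ preserves goodness and permutes the nonzero values of $f(y)$ transitively, so we may restrict to the tuples with $f(y)=(1,0,\dots,0)$. Such a tuple is bad if and only if $(f_1,\dots,f_d)$ fails to generate an $\fm_y$-primary ideal of multiplicity $\le(d+1)^dM$. This condition defines a closed cone $\Sigma\subset\Gamma(Y,\fm_y\sL^{d+1})^{d}$.

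Choose sections $x_0,\dots,x_d$ of $\sL$ such that $x_0(y)\ne0$ and $x_1,\dots,x_d$ generate a reduction of $\fm_y$. The tuples
\[
\textstyle f_i=\sum_{j=1}^{d+1}c_j\,x_i^j\,x_0^{d+1-j}\quad(1\le i\le d),\qquad(c_1,\dots,c_{d+1})\in k^{d+1},
\]
form a linear subspace of dimension $d+1$. If $j$ is the least index with $c_j\ne0$, then at $y$ these $f_i$ generate $(x_1^j,\dots,x_d^j)$, an ideal of multiplicity $j^d\,e(\sO_{Y,\,y})\le(d+1)^dM$. Thus this subspace meets $\Sigma$ only at the origin, and $\Sigma$ has codimension $\ge d+1$.
\end{proof}

\begin{lemma}\label{flatten}
Let $\pi\colon Y\to\bP^d_k$ be a finite, surjective map from a normal variety, with $d\ge2$, and let $o\in\bP^d(k)$ be a point over which $\pi$ is \'etale. Let
\[
P:=\Bl_o(\bP^d_k)\to B:=\bP^{d-1}_k
\]
be the $\bP^1$-bundle given by the projection from $o$. There is a birational map $B_1\to B$ from a projective variety with the following property. For every birational map $B'\to B_1$ from a normal variety, the normalization $Y'$ of $P':=P\times_BB'$ in $k(Y)$ is flat over $P'$.
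\end{lemma}

\begin{proof}
Let $\sA$ be the coherent $\sO_P$-algebra of the normal variety $Y\times_{\bP^d}P$. The open $P_0\subset P$ on which $\sA$ is locally free contains the generic fiber of $P\to B$. The open on which $\sA$ is \'etale contains the exceptional divisor, which is a section of $P\to B$, so it contains the generic point of every fiber.

Write $\sA^\vee$ as a quotient of a vector bundle and dualize. This embeds $\sA$ into a vector bundle $\sE$ in such a way that $\sQ:=\sE/\sA$ is locally free on $P_0$. By generic flatness, $\sQ$ defines a rational section of the Quot scheme of $\sE$ relative to $P\to B$. Let $B_1$ be the closure of this section.

For $B'$ as in the statement, we obtain an exact sequence
\[
0\to\sA'\to\sE_{P'}\to\sQ'\to0
\]
in which $\sQ'$ is $B'$-flat and agrees with $\sQ$ on the generic fiber. Thus $\sA'$ is $B'$-flat, and on each fiber it is a subsheaf of a vector bundle on $\bP^1$. It follows that $\sA'$ is locally free. Over $P_0$, the pullback of $\sQ$ is $B'$-flat as well, so it coincides with $\sQ'$ there. Hence $\sA'$ is the pullback of $\sA$ over $P_0$.

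A point of height $1$ in $P'$ either lies in the generic fiber or is the generic point of its fiber over $B'$. In both cases, the stalk of $\sA'$ at this point is the integral closure of the local ring in $k(Y)$: in the first case because $\sA$ is normal, and in the second because the stalk is \'etale over a discrete valuation ring. Therefore $\sA'$ and the pushforward of $\sO_{Y'}$ are reflexive subsheaves of $k(Y)$ on the normal variety $P'$ that agree in codimension $1$. They are equal, so $Y'$ is flat over $P'$.
\end{proof}

\begin{thm}\label{mult-pf}
Every projective variety $X$ of dimension $d$ admits a birational morphism from a normal, Cohen--Macaulay, projective variety whose multiplicities are $\le\mu(d)$. Consequently, Theorem~\textup{\ref{mult}} holds.
\end{thm}

\begin{proof}
We induct on $d$. For $d\le1$, the normalization is regular. For $d\ge2$, Proposition~\ref{albanese} and Lemma~\ref{projection} give a normal modification $Y\to X$ and a finite, generically \'etale map $\pi\colon Y\to\bP^d_k$ whose local degrees are at most
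\[
D:=(d+1)^d\,2^d\,d!=\mu(d)/\mu(d-1).
\]
Choose a $k$-point $o$ over which $\pi$ is \'etale, and let $B_1$ be as in Lemma~\ref{flatten}. By induction, there is a birational map $B'\to B_1$ with $B'$ normal, Cohen--Macaulay, projective, and of multiplicities $\le\mu(d-1)$. The $\bP^1$-bundle $P'$ over $B'$ has the same properties. The normal variety $Y'$ of Lemma~\ref{flatten} is finite and flat over $P'$, hence Cohen--Macaulay and projective. It maps birationally to $Y$, because $Y$ is the normalization of $\bP^d_k$ in $k(Y)$.

To bound its multiplicities, we pass to $\ov k$. Let $y'\in Y'$ be a closed point, with images $y\in Y$, $x'\in P'$, and $x\in\bP^d$. Set $S:=\sO^h_{\bP^d,\,x}$ and $S':=\sO^h_{P',\,x'}$. The map of domains $S\to S'$ is injective, since $P'\to\bP^d$ is dominant. The factor $\sO^h_{Y,\,y}\otimes_SS'$ of the coordinate ring of $Y\times_{\bP^d}\Spec S'$ therefore has generic rank $\deg_y\pi$. The map
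\[
Y'\times_{P'}\Spec S'\to Y\times_{\bP^d}\Spec S'
\]
is an isomorphism over the generic point of $S'$, and it carries the component $\Spec\sO^h_{Y',\,y'}$ into the spectrum of this factor. Hence the local degree of $Y'\to P'$ at $y'$ is at most $\deg_y\pi\le D$. By \eqref{mult-formula},
\[
e(\sO_{Y',\,y'})\le D\cdot\mu(d-1)=\mu(d).
\]

Finally, let $X$ be as in Theorem~\ref{mult}. By normalizing, treating the components separately, and using Chow's lemma, we reduce to the case when $X$ is an open of a normal, integral, projective $k$-scheme $\ov X$. After replacing $k$ by its algebraic closure in $k(X)$, which is again infinite and perfect, $\ov X$ is a variety. It remains to apply the first assertion to $\ov X$ and to restrict to $X$.
\end{proof}

\end{document}
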